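\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{note}{Note}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bif}{\operatorname{Bif}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\bf \Large The Bifurcation Locus for Complex H\'enon Maps.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the bifurcation locus of complex H\'enon maps is connected, in every degree and under every upper bound on the Jacobian, although its quadratic slices of small Jacobian have arbitrarily many components. We also show that a polynomial is a limit of H\'enon maps with homoclinic tangencies exactly when it is not hyperbolic.
\end{abstract}

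\section{Introduction. Bifurcations.}\label{intro}

Douady and Hubbard \cite{DH} proved that the Mandelbrot set $M$ is connected. Since $M$ is full, so is $\partial M$, the bifurcation locus of the quadratic family. We look for the two-dimensional form of this theorem.

Let $\mathcal P_d$ be the space of monic centered polynomials of degree $d\geq2$. We consider the H\'enon maps
$$f_{a,p}(x,y)=(p(x)-ay,\,x),\qquad (a,p)\in\mathcal H_d=\C^*\times\mathcal P_d .$$
The Jacobian of $f_{a,p}$ is $a$. For $d=2$ we write $p(x)=x^2+c$ and use $(a,c)$ as coordinates. We allow $a=0$ as a degenerate value, at which the dynamics is that of $p$.

A \emph{multiplier} of $f$ is an eigenvalue of $Df^n$ at a fixed point of $f^n$. In a holomorphic family the multipliers are multivalued holomorphic functions of the parameter.

\begin{definition}
A parameter of a holomorphic family is neutral if a non-constant branch of some multiplier has modulus one there. The bifurcation locus is the closure of the set of neutral parameters. The bifurcation locus of $\mathcal H_d$ is denoted by $\Bif_d$.
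\end{definition}

When $|a|<1$, this is the complement of the weak stability locus of Dujardin and Lyubich. We call a map \emph{hyperbolic} if the closure of its saddle points is a hyperbolic set. The following facts will be used.

\begin{lemma}[\cite{DL,BD}]\label{known}
Consider a holomorphic family of H\'enon maps of degree $d$ with $0<|a|<1$.
\begin{enumerate}
\item A parameter with a non-persistent homoclinic or heteroclinic tangency lies in the bifurcation locus.
\item If $|a|<d^{-2}$ throughout the family, then parameters with homoclinic tangencies are dense in the bifurcation locus.
\item Hyperbolic parameters lie outside the bifurcation locus. If a component of its complement contains one hyperbolic parameter, then all its parameters are hyperbolic.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{HOV,FS,IS}]\label{perturb}
If $p$ is a hyperbolic polynomial, then $f_{a,q}$ is hyperbolic for all $(a,q)\in\mathcal H_d$ close enough to $(0,p)$.
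\end{lemma}

The maps of Lemma \ref{perturb} are well understood. Their critical locus, the set of tangencies between the forward and backward escape foliations, was described by Lyubich and Robertson \cite{LR} when the Julia set of $p$ is connected, and by Firsova \cite{F} when $p$ is quadratic with disconnected Julia set. The present paper deals with the parameters that these descriptions leave out. As in \cite{F}, we extract information from the degeneration $a\to0$.

Computer pictures show the Mandelbrot set breaking into pieces as soon as $a\ne0$; see Bedford and Smillie \cite{BS} and Lipa \cite{Li}. Arai \cite{Ar} gave a computer-assisted construction of loops with nontrivial monodromy in the horseshoe locus. The set of parameters with connected Julia set is conjectured in \cite{list} to be disconnected. We show that the bifurcation locus, taken as a whole, stays in one piece.

Palis conjectured that every map can be approximated by hyperbolic maps or by maps with a homoclinic tangency. For $|a|<d^{-2}$, Lemma \ref{known} reduces this to the hyperbolicity of stable components, the analogue of the Fatou conjecture for polynomials. We prove the statement of Palis along $a=0$ without assuming the Fatou conjecture. Earlier instability results near $a=0$ used renormalization: Lyubich and Martens \cite{LM} treated real period-doubling maps, and Yampolsky and Yang \cite{YY} treated golden-mean semi-Siegel maps.

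\section{The shape of the bifurcation locus.}\label{statements}

\begin{theorem}\label{main}
Let $d\geq2$ and $0<r\leq\infty$. The set
$$\Bif_d\cap\{0<|a|<r\}$$
is connected. If $r\le1$, then the set of non-hyperbolic H\'enon maps of degree $d$ with $0<|a|<r$ is connected as well.
\end{theorem}

In degree two it is essential to let the Jacobian vary.

\begin{theorem}\label{slices}
For every $N$ there is $r>0$ such that, for each $a$ with $0<|a|<r$, the slice $\{c:(a,c)\in\Bif_2\}$ has at least $N$ connected components. The same holds for the bifurcation locus of the family $c\mapsto f_{a,\,x^2+c}$.
\end{theorem}

On the other hand, any two algebraic parameters are enough.

\begin{theorem}\label{algebraic}
\begin{enumerate}
\item Let $d\geq3$ and fix $a\neq0$. The bifurcation locus of the family $p\mapsto f_{a,p}$ is connected. If $|a|<1$, then the set of $p\in\mathcal P_d$ for which $f_{a,p}$ has an attracting cycle is connected.
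\item Every irreducible algebraic subvariety of $\mathcal H_d$ of dimension at least two has connected bifurcation locus.
\end{enumerate}
\end{theorem}

Finally we determine where the bifurcation locus reaches $a=0$. Closures are taken in $\C\times\mathcal P_d$.

\begin{theorem}\label{palis}
\begin{enumerate}
\item Let $\lambda\mapsto(a(\lambda),p_\lambda)$ be a holomorphic disk in $\C\times\mathcal P_d$ with $a(0)=0$ and $a\not\equiv0$. If $p_0$ has a critical point in its Julia set, then neutral parameters of this disk accumulate at $0$.
\item For $p\in\mathcal P_d$ the following are equivalent: $p$ is not hyperbolic; $(0,p)\in\overline{\Bif_d}$; $(0,p)$ is a limit of H\'enon maps with homoclinic tangencies.
\item If $0<|a|<1$ and $f_{a,p}$ is not hyperbolic, then the segment $\{(ta,p):0\le t\le1\}$ meets $\overline{\Bif_d}$. If moreover $|a|<d^{-2}$, then every neighborhood of this segment contains a map with a homoclinic tangency.
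\end{enumerate}
\end{theorem}

\begin{note}
Part (3) is the Palis dichotomy up to an error of size $|a|$. We do not remove this error, so the conjecture itself is not settled here. We also do not know whether the quadratic maps with an attracting cycle form a connected set.
\end{note}

\begin{note}
A stable non-hyperbolic component of $\mathcal P_d$, if one exists, lies in $\overline{\Bif_d}$. Thus the Fatou conjecture holds if and only if $\overline{\Bif_d}\cap\{a=0\}$ is the bifurcation locus of $\mathcal P_d$. In part (1) it would not be enough to assume that $p_0$ is non-hyperbolic, since Radu and Tanase \cite{RT} found stable disks through parabolic polynomials.
\end{note}

\section{Strategy of proof.}

In Section \ref{multipliers} we write the set of neutral parameters as a union of algebraic hypersurfaces.

In Section \ref{quadratic} we treat $d=2$. Each neutral curve reaches $a=0$. By the maximum principle, a separation of the bifurcation locus would propagate to $a=0$ and separate $\partial M$.

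In Section \ref{higher} we prove Theorem \ref{algebraic}. Level sets of two algebraically independent multipliers have to meet, so a separation would force all multipliers to be functions of one variable. The use of multipliers as algebraic functions on a family goes back to McMullen \cite{McM}.

Sections \ref{degenerate} and \ref{chebyshev} rest on one observation. The image of a critical point depends, to first order in $a$, on the point that preceded it. Hence a critical value splits into several values at mutual distance of order $|a|$. In Section \ref{degenerate} we show that a stable disk cannot accommodate this splitting on the Julia set. In Section \ref{chebyshev} we use the splitting near $c=-2$ to find circles that cut the slices.

The proofs of Theorems \ref{main} and \ref{palis} are completed in Section \ref{final}.

\section{Multipliers.}\label{multipliers}

We write an orbit as a sequence $(x_j)$, where $f(x_j,x_{j-1})=(x_{j+1},x_j)$. Then
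\begin{equation}\label{orbit}
x_{j+1}+ax_{j-1}=p(x_j),
\end{equation}
and tangent vectors obey $v_{j+1}+av_{j-1}=p'(x_j)v_j$. Taking the supremum of $|x_j|$ in (\ref{orbit}) shows that bounded two-sided orbits are bounded locally uniformly in $(a,p)\in\C\times\mathcal P_d$.

The fixed points of $f^n$ are the solutions of (\ref{orbit}) with $j\in\mathbb Z/n\mathbb Z$. These equations have leading terms $x_j^d$, so they define a free module of rank $d^n$ over the polynomial functions of $(a,p)$. Consequently
$$\chi_n(a,p,w)=\prod_{f^n(z)=z}\det\bigl(w\,\mathrm{Id}-Df^n(z)\bigr),$$
with the fixed points counted with multiplicity, is a polynomial in $(a,p,w)$ that is monic in $w$. Its roots are the multipliers. At $a=0$ its nonzero roots are the nonzero numbers $(p^n)'(x)$ with $p^n(x)=x$.

\begin{lemma}\label{cone}
Let $(x_j)$ be an $n$-periodic orbit with $q_j=p'(x_j)\neq0$ for all $j$. Suppose $|a|\le\delta|q_jq_{j-1}|$ for all $j$, where $\delta\le1/4$. Then one multiplier of the orbit equals $\prod_{j=1}^n q_j\tau_j$, with $|\tau_j-1|\le2\delta$.
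\end{lemma}

\begin{proof}
Each map $\tau\mapsto1-a/(q_jq_{j-1}\tau)$ sends the disk $|\tau-1|\le2\delta$ into itself. A fixed point of their composition gives an $n$-periodic sequence with $\tau_j=1-a/(q_jq_{j-1}\tau_{j-1})$. Then $v_{j+1}=q_j\tau_jv_j$ defines a solution of the tangent equation, hence an eigenvector.
\end{proof}

\begin{lemma}\label{horseshoe}
Let $a$ range over a bounded set and let $p(x)=x^d+c$. If $|c|$ is large enough, then all periodic points are saddles.
\end{lemma}

\begin{proof}
By (\ref{orbit}), $\max|x_j|=O(|c|^{1/d})$. Using (\ref{orbit}) again, $\min|x_j|\to\infty$ as $c\to\infty$. By Lemma \ref{cone}, one multiplier has modulus greater than $\max(1,|a|^n)$. The product of the two multipliers is $a^n$.
\end{proof}

Every irreducible component of $\{\chi_n=0\}$ projects onto the whole parameter space. So Lemma \ref{horseshoe} shows that in $\mathcal H_d$, and in each slice $a=\mathrm{const}$, a constant branch of a multiplier cannot belong to a non-saddle cycle. In these families the neutral parameters are therefore exactly the zeros of the polynomials $\chi_n(\cdot,\cdot,w)$ with $n\geq1$ and $|w|=1$.

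\section{Bifurcation locus of the quadratic family.}\label{quadratic}

Fix $r<\infty$. A \emph{neutral curve} is an irreducible component of one of the analytic sets
$$\{(a,c):\ |a|<r,\ \chi_n(a,c,w)=0\},\qquad |w|=1.$$
We call it \emph{rational} if $w$ is a root of unity, and \emph{irrational} otherwise.

By Lemma \ref{horseshoe}, $c$ is bounded on all neutral curves by one constant. Hence each neutral curve $\Gamma$ is a finite branched cover of the disk $|a|<r$. In particular its fiber $\Gamma(0)\subset\C$ over $a=0$ is nonempty, and $\Gamma\setminus\{a=0\}$ is connected.

The next lemma is a standard property of analytic multifunctions; compare \cite{Sl}.

\begin{lemma}\label{max}
Let $\Gamma_1,\Gamma_2$ be disjoint neutral curves and let $0<s<r$. Then
$$\dist(\Gamma_1(0),\Gamma_2(0))\ \geq\ \min_{|a|=s}\dist(\Gamma_1(a),\Gamma_2(a)).$$
\end{lemma}

\begin{proof}
The set $\{(a,c_1,c_2):(a,c_i)\in\Gamma_i\}$ is an analytic curve, each of whose components is a finite branched cover of the disk. Apply the maximum principle to the holomorphic function $1/(c_1-c_2)$ on it.
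\end{proof}

\begin{lemma}\label{quadconn}
The set $\Bif_2\cap\{0<|a|<r\}$ is connected.
\end{lemma}

\begin{proof}
Suppose this set is the disjoint union of two nonempty relatively closed sets $B_1$ and $B_2$. Each neutral curve, with $a=0$ removed, lies in one $B_i$. We call $i$ its color. Both colors occur, because neutral parameters are dense in the bifurcation locus. The sets $B_i\cap\{|a|=r/2\}$ are compact and disjoint. Let $\delta>0$ be the distance between them.

Let $P_i$ be the union of the fibers $\Gamma(0)$ over the rational curves of color $i$. Let $I_i$ be the same union over the irrational curves of color $i$. Then $P_1\cup P_2$ is the set of parabolic parameters of $x^2+c$, and $I_1\cup I_2$ is the set of parameters with an irrationally indifferent cycle. Each of these two sets is a dense subset of $\partial M$ \cite{MSS,DH}.

A quadratic polynomial has at most one non-repelling cycle \cite{Do}. So a rational curve and an irrational curve cannot meet at $a=0$. If their colors differ, they do not meet elsewhere either. Lemma \ref{max} gives
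$$\dist(P_1,I_2)\geq\delta,\qquad \dist(P_2,I_1)\geq\delta .$$
The first inequality and $\partial M=\overline{I_1}\cup\overline{I_2}$ imply $\overline{P_1}\subset\overline{I_1}$. The second then shows that $\overline{P_1}$ and $\overline{P_2}$ are disjoint. Their union is the connected set $\partial M$, so one of them is empty.

Say $P_2=\emptyset$. Then $P_1$ is dense in $\partial M$, which forces $I_2=\emptyset$. Thus no curve has color $2$, a contradiction.
\end{proof}

\section{Bifurcation locus of algebraic families.}\label{higher}

Let $\Lambda\subset\mathcal H_d$ be an irreducible algebraic subvariety. A \emph{marked multiplier} of period $n$ consists of an irreducible normal variety $W$, a finite surjective morphism $\pi:W\to\Lambda$, and a regular function $w$ on $W$ with $\chi_n(\pi(q),w(q))=0$ for all $q\in W$.

Every branch of a multiplier comes from a marked one: normalize a component of $\{\chi_n=0\}\subset\Lambda\times\C$. Finitely many marked multipliers can be defined on the same $W$. For this, normalize a component of the fiber product that dominates $\Lambda$; it maps onto each factor.

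We say that $\Lambda$ has \emph{rank at least two} if it has two algebraically independent marked multipliers. Equivalently, the coefficients of all the $\chi_n$ generate a field of transcendence degree at least two on $\Lambda$.

\begin{lemma}\label{liouville}
Suppose $\Lambda$ has rank at least two. For each $n$ let $X_n\subset\C$ be a nonempty set without isolated points. Let $Y\subset\Lambda$ be the union of the sets $\pi(w^{-1}(X_n))$ over all $n$ and all non-constant marked multipliers $w$ of period $n$. Then $Y$ is nonempty and connected.
\end{lemma}

\begin{proof}
Let $w$ be a non-constant marked multiplier of period $n$ on $W$. The integral closure of $\C[w]$ in $\C(W)$ consists of regular functions, since $W$ is normal. It gives a factorization $w=\varphi\circ s$, where $s:W\to S$ is a morphism to a curve and $\varphi:S\to\C$ is finite. The field $\C(S)$ is algebraically closed in $\C(W)$. By Bertini's theorem \cite[II.6.3]{Sh}, all but finitely many fibers of $s$ are irreducible, hence connected.

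Call a nonempty irreducible fiber $s^{-1}(t)$ \emph{good} if $\varphi(t)\in X_n$. A good fiber projects to a connected subset of $Y$. Since $w$ omits only finitely many values, it has infinitely many good fibers. Since $w$ is an open map and $X_n$ has no isolated points, every neighborhood of a point of $w^{-1}(X_n)$ meets infinitely many good fibers.

Suppose $Y=Y_1\sqcup Y_2$ with both parts nonempty and relatively open. Say that $w$ \emph{has color $i$} if infinitely many of its good fibers project into $Y_i$. Every non-constant $w$ has at least one color, and it may have both. Choose a point in each $Y_i$. By the previous paragraph we obtain, on a common $W$, marked multipliers $w_1$ of color $1$ and $w_2$ of color $2$, together with an algebraically independent pair $w_3,w_4$.

If $w$ has color $1$ and $w'$ has color $2$, then they are algebraically dependent. Indeed, otherwise $(s,s'):W\to S\times S'$ is dominant, so its image contains a nonempty Zariski open set. A product of two infinite sets is Zariski dense in $S\times S'$. Hence a good fiber over $Y_1$ meets a good fiber over $Y_2$, which is impossible.

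It follows that $w_2$ is algebraic over $\C(w_1)$, and that each of $w_3,w_4$ is algebraic over $\C(w_1)$ or over $\C(w_2)$. This contradicts the independence of $w_3$ and $w_4$.
\end{proof}

\begin{lemma}\label{rank}
For $d\geq3$ and $a\neq0$, the slice $\{a\}\times\mathcal P_d$ has rank at least two.
\end{lemma}

\begin{proof}
Pass to the finite cover given by $p(x)-(1+a)x=\prod_{i=1}^d(x-z_i)$, where $\sum z_i=0$. The trace of $Df$ at the fixed point $(z_i,z_i)$ is
$$t_i=1+a+\prod_{j\neq i}(z_i-z_j).$$
The function $t_1$ is not constant. On the hyperplane $z_1=z_2$ it is constant, while $t_3$ is not. An irreducible relation $Q(t_1,t_3)=0$ would therefore be divisible by $t_1-1-a$, and so would make $t_1$ constant. Hence $t_1$ and $t_3$ are algebraically independent. Each has the form $w+a/w$ for a marked multiplier $w$.
\end{proof}

For arbitrary subvarieties we need the following result of Cantat and Dujardin. It is not used in the proof of Theorem \ref{main}.

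\begin{lemma}[\cite{CD}]\label{CD}
An irreducible algebraic subvariety of $\mathcal H_d$ along which all saddle points persist as saddles is a single point.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{algebraic}]
(1) Apply Lemmas \ref{rank} and \ref{liouville} with $X_n$ the unit circle. The set of neutral parameters is connected, and so is its closure. For attracting cycles take $X_n=\{|a|^n<|w|<1\}$. By the end of Section \ref{multipliers}, the resulting set $Y$ is exactly the set of maps with an attracting cycle.

(2) By Lemma \ref{liouville} it suffices to show that $\Lambda$ has rank at least two. Suppose not. If some coefficient $h$ of some $\chi_n$ is non-constant on $\Lambda$, let $Z$ be an irreducible component of a nonempty fiber of $h$. Otherwise let $Z=\Lambda$. Then $\dim Z\geq1$. In the first case every other coefficient is algebraic over $\C(h)$, so it takes finitely many values on $Z$ and is constant there. In both cases all multipliers are constant along $Z$. This contradicts Lemma \ref{CD}.
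\end{proof}

\section{Bifurcation locus near $a=0$.}\label{degenerate}

Here we prove Theorem \ref{palis}(1). Put $p=p_0$ and let $J$ be its Julia set. Suppose that neutral parameters do not accumulate at $0$. After shrinking and rescaling, we may assume that the family is holomorphic near the closed unit disk $\overline{\mathbb D}$, and that $0<|a|<1$ and no parameter is neutral on $\mathbb D\setminus\{0\}$. Write
$$a(\lambda)=a_k\lambda^k+O(\lambda^{k+1}),\qquad k\geq1,\quad a_k\neq0 .$$
Let $R$ bound the coordinates of all bounded two-sided orbits of the family.

\begin{lemma}\label{continuation}
Every two-sided orbit $(x_j)$ of $p$ in $J$ extends to a sequence of holomorphic functions $x_j(\lambda)$ on $\mathbb D$ that satisfy (\ref{orbit}) and are bounded by $R$.
\end{lemma}

\begin{proof}
A repelling cycle of $p$ gives a saddle cycle at $\lambda=0$. By the implicit function theorem it can be continued along any path for as long as it remains a saddle. If it ceased to be one, a non-constant multiplier would reach the unit circle. Such a parameter is neutral and is not isolated among neutral parameters, which is excluded. As $\mathbb D$ is simply connected, the lemma holds for repelling cycles.

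In general, approximate $x_{-m}$ by a repelling periodic point so closely that the two orbits differ by less than $1/m$ at all times $|j|\le m$. Let $m\to\infty$ and apply Montel's theorem with a diagonal argument.
\end{proof}

\begin{lemma}\label{splitting}
Let $z$ be a repelling periodic point of $p$, and let $p(y)=p(y')=z$. Then
$$|a_k|\,|y-y'|\le 2R\,|p'(z)|.$$
\end{lemma}

\begin{proof}
Choose two-sided orbits of $p$ with $x_0=x_0'=z$, $x_{-1}=y$ and $x'_{-1}=y'$. Extend them by Lemma \ref{continuation} and put
$$e_j(\lambda)=x_j(\lambda)-x_j'(\lambda)=\sum_{m\geq0} e_{j,m}\lambda^m .$$
Then $|e_{j,m}|\le2R$ by the Cauchy estimates, and $e_{j,0}=0$ for $j\geq0$. Subtracting the two equations (\ref{orbit}) gives
\begin{equation}\label{difference}
e_{j+1}=q_je_j-ae_{j-1},
\end{equation}
where $q_j$ is a divided difference of $p_\lambda$. It is holomorphic, and $q_j(0)=p'(p^j(z))$ for $j\geq0$. Because $z$ is repelling, the only bounded solution of $b_{j+1}=q_j(0)b_j$ on a half-line $j\geq j_0\geq0$ is zero.

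We claim that $e_{j,m}=0$ for all $j\geq0$ and $m<k$. If this holds for smaller $m$, the coefficient of $\lambda^m$ in (\ref{difference}) reads $e_{j+1,m}=q_j(0)e_{j,m}$ for $j\geq0$. Boundedness gives the claim by induction.

The coefficient of $\lambda^k$ now reads
$$e_{j+1,k}=q_j(0)e_{j,k}-a_ke_{j-1,0},\qquad j\geq0 .$$
For $j\geq1$ the last term vanishes, so boundedness gives $e_{1,k}=0$. For $j=0$ we obtain $p'(z)e_{0,k}=a_k(y-y')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{palis}(1)]
Let $\omega\in J$ be a critical point, and let repelling periodic points $z$ tend to $\omega$. By Lemma \ref{splitting}, the diameter of $p^{-1}(z)$ tends to zero. So $p^{-1}(\omega)$ is a single point $y$, and $p(x)=\omega+(x-y)^d$. The only critical point of this polynomial is $y$. Hence $\omega=y$ is a superattracting fixed point, contrary to $\omega\in J$.
\end{proof}

\section{Slices near $c=-2$.}\label{chebyshev}

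In this section $d=2$, the integer $N$ is fixed, and $\eps=|a|$ is small. The letter $C$ denotes constants independent of $\eps$, and all error terms are uniform as $\eps\to0$.

Choose a sign $\sigma=\pm1$ with $\operatorname{Re}(\sigma a)<\eps/100$. We replace $c$ by the parameter $\zeta$ defined by
$$c=-2+\gamma,\qquad \gamma=\frac38\Bigl(\frac a3+4\sqrt2\,\sigma a-\zeta\Bigr),$$
and we assume $|\zeta|\le2\eps$. Put
$$T(x)=x^2-2,\qquad E(w)=2\cosh\sqrt w .$$
The function $E$ is entire, $E(w)=2+w+O(w^2)$, and $E(4w)=T(E(w))$. Let $g$ be the Green function of $[-2,2]$. It satisfies $g\circ T=2g$ and $g(E(w))=|\operatorname{Re}\sqrt w|$.

\subsection{Passing near the critical point.}

\begin{lemma}\label{segment}
Every bounded two-sided orbit satisfies $|x_j|\le2+O(\eps)$, $x_{j+1}=T(x_j)+O(\eps)$ and $\dist(x_j,[-2,2])=O(\sqrt\eps)$.
\end{lemma}

\begin{proof}
The number $m=\sup|x_j|$ satisfies $m^2\le(1+\eps)m+|c|$. This gives the first two claims. On bounded sets $g$ is H\"older of exponent $1/2$, so $2g(x_j)\le g(x_{j+1})+C\sqrt\eps$. Taking suprema gives $g(x_j)\le C\sqrt\eps$. Finally, $\dist(x,[-2,2])\le Cg(x)$ on bounded sets.
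\end{proof}

\begin{lemma}\label{shadow}
Let $|x_0|^2\le C\eps$ and $|x_{-1}|\le3$, and put
$$\eta=\zeta-4x_0^2+4a(x_{-1}-\sigma\sqrt2).$$
If $n\geq1$ and $4^n\eps\le C$, then
$$x_{n+2}=E(4^n\eta)+O\bigl(|x_0|+\eps\log(1/\eps)\bigr).$$
\end{lemma}

\begin{proof}
The map has a fixed point $(\beta,\beta)$ with $\beta=2+(2a-\gamma)/3+O(\eps^2)$. The numbers $u_j=x_j-\beta$ satisfy
$$u_{j+1}=2\beta u_j+u_j^2-au_{j-1}.$$
We have $x_1=-2+\gamma+x_0^2-ax_{-1}$. Therefore $u_1=-4+O(\eps)$ and
$$u_2=-4x_0^2+4ax_{-1}-\tfrac83\gamma-\tfrac23a+O(\eps|x_0|+\eps^2)=\eta-a+O(\eps|x_0|+\eps^2).$$
It follows that $u_3=4\eta+O(\eps|x_0|+\eps^2)$.

Put $v_k=E(4^k\eta)-2$ and $\Delta_k=u_{k+2}-v_k$ for $1\le k\le n$. Then $v_{k+1}=4v_k+v_k^2$, $|v_k|\le C4^k\eps$ and $\Delta_1=O(\eps|x_0|+\eps^2)$. As long as $|\Delta_i|\le4^i\eps$ for all $i\le k$, we have
$$|\Delta_{k+1}|\le(4+C4^k\eps)|\Delta_k|+C4^k\eps^2 .$$
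Since $\sum_{k\le n}4^k\eps$ is bounded, this gives
$$|\Delta_k|\le C4^k\eps\,(|x_0|+k\eps).$$
As $n=O(\log(1/\eps))$, the assumption $|\Delta_k|\le4^k\eps$ is maintained up to $k=n$, and the lemma follows.
\end{proof}

Thus the critical value splits in two, according to the sign of $x_{-1}\approx\pm\sqrt2$. With our choice of $\sigma$, one of the two values escapes.

\begin{lemma}\label{escape}
No bounded two-sided orbit has $x_{-1}=-\sigma\sqrt2+o(1)$ and $x_0^2=-t+o(\eps)$ with $0\le t\le C\eps$.
\end{lemma}

\begin{proof}
Here $\eta=\zeta+4t-8\sqrt2\,\sigma a+o(\eps)$. By the choice of $\sigma$, the point $4t-8\sqrt2\,\sigma a$ is at distance more than $11\eps$ from $(-\infty,0]$. So $\eta$ is at distance more than $8\eps$ from this half-line. Choose $k$ with $1\le4^k\eps<4$. Then $4^k\eta$ lies in a fixed compact subset of $\C\setminus(-\infty,0]$, so $g(E(4^k\eta))$ is bounded below. By Lemma \ref{shadow}, this contradicts Lemma \ref{segment} for $x_{k+2}$.
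\end{proof}

\subsection{Circles without bifurcations.}

Put $\theta=\pi/2$ if $\sigma=-1$, and $\theta=3\pi/2$ if $\sigma=1$. In both cases
$$2\cos\theta=0,\qquad 2\cos(\theta/2)=-\sigma\sqrt2 .$$
Call $n$ \emph{admissible} if $4^{-N-2}\eps<4^{-n}\theta^2<\eps$. There are at least $N+1$ consecutive admissible integers. For admissible $n$ consider the condition
\begin{equation}\label{annulus}
\bigl|\,4^n\theta^{-2}|\zeta|-1\,\bigr|<\eps .
\end{equation}
For fixed $\sigma$ and $n$, the choice of $\sigma$, admissibility and (\ref{annulus}) are open conditions on $(a,c)$.

\begin{lemma}\label{gap}
Under (\ref{annulus}), every bounded two-sided orbit satisfies $|x_j|\geq\eps^{4/5}$ for all $j$.
\end{lemma}

\begin{proof}
Suppose $|x_0|<\eps^{4/5}$. Then $x_{-1}=\pm\sqrt2+O(\eps^{4/5})$. Lemma \ref{escape} with $t=0$ excludes the sign $-\sigma$. Hence $\eta=\zeta+O(\eps^{8/5})$. Write $4^n\zeta=-(\theta e^{i\phi})^2(1+O(\eps))$ with $|\phi|\le\pi/2$. Lemma \ref{shadow} gives
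$$x_{n+2}=2\cos(\theta e^{i\phi})+O(\eps^{3/5}),\qquad x_{n+1}=2\cos(\theta e^{i\phi}/2)+o(1).$$
Since $g(2\cos(\theta e^{i\phi}))=\theta|\sin\phi|$, Lemma \ref{segment} shows that $\phi=o(1)$. Therefore $x_{n+1}=-\sigma\sqrt2+o(1)$ and
$$x_{n+2}=-2i\theta\phi\sin\theta+O(\phi^2)+O(\eps^{3/5}).$$
By Lemma \ref{segment} the imaginary part of $x_{n+2}$ is $O(\sqrt\eps)$, so $\phi=O(\sqrt\eps)$. Thus
$$x_{n+2}^2=-4\theta^2\phi^2+O(\eps^{11/10}).$$
This contradicts Lemma \ref{escape}, applied at time $n+2$.
\end{proof}

\begin{lemma}\label{saddles}
Under (\ref{annulus}), all periodic points are saddles.
\end{lemma}

\begin{proof}
Let $(x_j)$ have period $m$. We use a truncation of the Chebyshev metric. By Lemma \ref{segment} and the identity $4-T(x)^2=x^2(4-x^2)$, there is a constant $A$ with
$$|4-x_{j+1}^2|\le|x_j|^2|4-x_j^2|+A\eps .$$
Put $\rho_j=|4-x_j^2|+A\eps$. Then
\begin{equation}\label{rho}
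\rho_{j+1}\le|x_j|^2|4-x_j^2|+2A\eps\le5\rho_j .
\end{equation}
Call $j$ \emph{deep} if $|x_j|^2<100A\eps$.

If $j$ is not deep, then
$$\rho_{j+1}\le1.01\,|x_j|^2\rho_j .$$
For $|x_j|^2\geq2$ this follows from $2A\eps\le|x_j|^2A\eps$. For $|x_j|^2<2$ it follows from $|4-x_j^2|>2$.

If $j$ is deep, then $\rho_j\geq3$ and $\rho_{j+1}\le C\eps$. By Lemma \ref{gap},
$$\rho_{j+1}\le C\eps^{-3/5}|x_j|^2\rho_j .$$
Moreover, by (\ref{rho}), the next deep index $j'$ satisfies $5^{j'-j}\geq1/(C\eps)$. For small $\eps$ the factor $C\eps^{-3/5}$ is thus at most $5^{2(j'-j)/3}$.

Multiplying these inequalities over a period, we get
$$\prod_{j=1}^m|2x_j|^2\geq\Bigl(\frac{4}{1.01\cdot5^{2/3}}\Bigr)^m\geq1.3^{\,m}.$$
If $|x_j|\le1$, then $|x_{j+1}|\geq1/2$. Hence $|x_jx_{j+1}|\geq\eps^{4/5}/2$ for all $j$, and Lemma \ref{cone} applies with $\delta=O(\eps^{1/5})$. It gives a multiplier of modulus greater than one. The other multiplier has modulus less than one, because $|a|<1$.
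\end{proof}

\subsection{Tangencies between the circles.}

\begin{lemma}\label{tangency}
Fix $a$, and let $n$ and $n+1$ be admissible. Then the annulus
$$4^{-n-1}\theta^2<|\zeta|<4^{-n}\theta^2$$
contains a parameter with a non-persistent heteroclinic tangency.
\end{lemma}

\begin{proof}
For $(a,c)=(0,-2)$ and $x_0$ near $0$, consider the backward orbit
$$x_{-1}=\sigma\sqrt{x_0+2},\qquad x_{j-1}=\sqrt{x_j+2}\quad(j\le-1).$$
It tends to $2$, and $|2x_j|>3/2$ for $j\le-1$. The implicit function theorem in the space of bounded sequences continues it to nearby parameters. So the unstable manifold of $(\beta,\beta)$ contains a graph
$$y=h^u(x)=\sigma\sqrt{x+2}+O(\eps)$$
over a fixed neighborhood of $0$. In the same way, continue the forward orbit $x_j=-1$, $j\geq0$. This shows that the stable manifold of the fixed point near $(-1,-1)$ contains a graph $x=h^s(y)=-1+O(\eps)$ over $|y|<3$. Both graphs depend holomorphically on the parameters.

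Put $\xi_0=-(2\pi/3)^2$. Then $E(\xi_0)=-1$, $E'(\xi_0)\neq0$ and $E(\xi_0/4)=1$. Let $m=n+1$ if $\theta=\pi/2$, and $m=n-1$ if $\theta=3\pi/2$. For $\xi$ in a fixed neighborhood of $\xi_0$, the parameter $\zeta=4^{-m}\xi$ lies in our annulus. Start an orbit at $x_0=2^{-m}t$, $x_{-1}=h^u(x_0)$, and set
$$F(t,\xi)=x_{m+2}-h^s(x_{m+1}).$$
By Lemma \ref{shadow}, $F$ is holomorphic on a fixed neighborhood of $(0,\xi_0)$. It converges there uniformly, as $\eps\to0$, to
$$F_0(t,\xi)=E(\xi-4t^2)+1 .$$
The map $(F_0,\partial_tF_0)$ has a nondegenerate zero at $(0,\xi_0)$. So for small $\eps$ the map $(F,\partial_tF)$ has a zero nearby, at which $\partial_\xi F\neq0$ and $\partial_t^2F\neq0$. This is a quadratic tangency between the two invariant manifolds, and it unfolds as $\xi$ varies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slices}]
By Lemma \ref{saddles}, each circle $|\zeta|=4^{-n}\theta^2$ with $n$ admissible has a neighborhood in $\mathcal H_2$ without neutral parameters. So these circles miss $\Bif_2$. They bound at least $N$ disjoint annuli. By Lemmas \ref{tangency} and \ref{known}(1), each annulus meets the bifurcation locus of the one-parameter family, which is contained in the slice of $\Bif_2$.
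\end{proof}

\section{Description of the bifurcation locus.}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
For $d=2$ and finite $r$, the first statement is Lemma \ref{quadconn}. The case $r=\infty$ follows by taking an increasing union.

Let $d\geq3$, and let $Y$ be the set of neutral parameters with $0<|a|<r$. Suppose $Y=Y_1\sqcup Y_2$ with both parts relatively open. By Lemmas \ref{liouville} and \ref{rank}, each slice $a=\mathrm{const}$ of $Y$ is nonempty and connected, so it lies in one $Y_i$.

The set of $a$ whose slice lies in $Y_i$ is open. Indeed, let $(a_0,p_0)\in Y_i$, so that $\chi_n(a_0,p_0,w)=0$ for some $n$ and some $w$ with $|w|=1$. By Lemma \ref{horseshoe}, $\chi_n(a_0,\cdot,w)$ is not identically zero. By Hurwitz's theorem, $\chi_n(a,\cdot,w)$ has a zero near $p_0$ for every $a$ near $a_0$.

The punctured disk is connected, so one $Y_i$ is empty. Thus $Y$ and its closure in $\{0<|a|<r\}$ are connected.

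Now let $r\le1$ and $d\geq2$. By Lemma \ref{known}(3), the non-hyperbolic maps with $0<|a|<r$ form the union of the bifurcation locus and some components of its complement. Each such component has a boundary point in the bifurcation locus. So the union is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{palis}(2) and (3)]
If $p$ is hyperbolic, then all H\'enon maps near $(0,p)$ are hyperbolic by Lemma \ref{perturb}. They have no homoclinic tangencies and lie outside $\Bif_d$.

If $p$ is not hyperbolic, then by the classification of Fatou components it has a critical point in its Julia set or an indifferent cycle. In the first case, part (1) for the disk $\lambda\mapsto(\lambda,p)$ gives $(0,p)\in\overline{\Bif_d}$.

In the second case, $\chi_n(0,p,w_0)=0$ with $|w_0|=1$. On a branch of $\{\chi_n=0\}$ through this point, the function $w$ is non-constant by Lemma \ref{horseshoe}. So the set $\{|w|=1\}$ has real codimension one on this branch near the point, and it is not contained in $\{a=0\}$. Again $(0,p)\in\overline{\Bif_d}$. In both cases Lemma \ref{known}(2) provides homoclinic tangencies arbitrarily close to $(0,p)$. This proves (2).

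For (3), suppose the segment misses $\overline{\Bif_d}$. It then has a connected neighborhood $U\subset\{|a|<1\}$ that misses $\overline{\Bif_d}$. By (2), $p$ is hyperbolic. So $U\setminus\{a=0\}$ contains hyperbolic maps, by Lemma \ref{perturb}. This set is connected, and Lemma \ref{known}(3) shows that $f_{a,p}$ is hyperbolic. The statement about tangencies follows from Lemma \ref{known}(2).
\end{proof}

\section{List of standard notations}

\begin{center}
\begin{tabular}{|l|l|p{9cm}|}\hline
{\bf Notation} & {\bf Section} & {\bf Meaning}\\ \hline
$M$ & \ref{intro} & the Mandelbrot set\\ \hline
$\mathcal P_d$ & \ref{intro} & monic centered polynomials of degree $d$\\ \hline
$f_{a,p}$, $\mathcal H_d$ & \ref{intro} & the H\'enon map of Jacobian $a$, and the space of such maps\\ \hline
$\Bif_d$ & \ref{intro} & the bifurcation locus of $\mathcal H_d$\\ \hline
$(x_j)$ & \ref{multipliers} & an orbit, written as a solution of (\ref{orbit})\\ \hline
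$\chi_n$ & \ref{multipliers} & the polynomial whose roots are the multipliers at the fixed points of $f^n$\\ \hline
$\Gamma$, $\Gamma(a)$ & \ref{quadratic} & a neutral curve and its fiber over $a$\\ \hline
$(W,\pi,w)$ & \ref{higher} & a marked multiplier\\ \hline
$\eps$, $\sigma$, $\zeta$ & \ref{chebyshev} & $|a|$, a sign adapted to $a$, and the parameter replacing $c$\\ \hline
$T$, $E$, $g$ & \ref{chebyshev} & the map $x^2-2$, its linearizer at $2$, and its Green function\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem[Ar16]{Ar} Z. Arai. On loops in the hyperbolic locus of the complex H\'enon map and their monodromies. Physica D, 334:133--140, 2016.

\bibitem[BS06]{BS} E. Bedford and J. Smillie. The H\'enon family: the complex horseshoe locus and real parameter space. Contemp. Math., 396:21--36, 2006.

\bibitem[BD17]{BD} P. Berger and R. Dujardin. On stability and hyperbolicity for polynomial automorphisms of $\C^2$. Ann. Sci. \'Ec. Norm. Sup\'er., 50:449--477, 2017.

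\bibitem[B+23]{list} P. Berger et al. H\'enon maps: a list of open problems. arXiv:2312.03907.

\bibitem[CD26]{CD} S. Cantat and R. Dujardin. Multiplier rigidity for complex H\'enon maps. arXiv:2603.09445.

\bibitem[Do83]{Do} A. Douady. Syst\`emes dynamiques holomorphes. S\'eminaire Bourbaki, Ast\'erisque 105--106:39--63, 1983.

\bibitem[DH84]{DH} A. Douady and J. H. Hubbard. \'Etude dynamique des polyn\^omes complexes. Publ. Math. Orsay, 1984--1985.

\bibitem[DL15]{DL} R. Dujardin and M. Lyubich. Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$. Invent. Math., 200:439--511, 2015.

\bibitem[Fi11]{F} T. Firsova. The critical locus for complex H\'enon maps. arXiv:1102.3924.

\bibitem[FS92]{FS} J. E. Forn{\ae}ss and N. Sibony. Complex H\'enon mappings in $\C^2$ and Fatou--Bieberbach domains. Duke Math. J., 65:345--380, 1992.

\bibitem[HOV95]{HOV} J. H. Hubbard and R. W. Oberste-Vorth. H\'enon mappings in the complex domain II. Projective and inductive limits of polynomials. In Real and Complex Dynamical Systems, pp. 89--132, Kluwer, 1995.

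\bibitem[IS10]{IS} Y. Ishii and J. Smillie. Homotopy shadowing. Amer. J. Math., 132:987--1029, 2010.

\bibitem[Li09]{Li} C. Lipa. Monodromy and H\'enon mappings. Ph.D. thesis, Cornell University, 2009.

\bibitem[LM11]{LM} M. Lyubich and M. Martens. Renormalization in the H\'enon family, II: the heteroclinic web. Invent. Math., 186:115--189, 2011.

\bibitem[LR21]{LR} M. Lyubich and J. W. Robertson. The critical locus and rigidity of foliations of complex H\'enon maps. arXiv:2101.12148.

\bibitem[MSS83]{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan. On the dynamics of rational maps. Ann. Sci. \'Ec. Norm. Sup., 16:193--217, 1983.

\bibitem[McM87]{McM} C. McMullen. Families of rational maps and iterative root-finding algorithms. Ann. of Math., 125:467--493, 1987.

\bibitem[RT15]{RT} R. Radu and R. Tanase. Semi-parabolic tools for hyperbolic H\'enon maps and continuity of Julia sets in $\C^2$. arXiv:1508.03625.

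\bibitem[Sh13]{Sh} I. R. Shafarevich. Basic Algebraic Geometry 1. Third edition, Springer, 2013.

\bibitem[S\l81]{Sl} Z. S\l odkowski. Analytic set-valued functions and spectra. Math. Ann., 256:363--386, 1981.

\bibitem[YY19]{YY} M. Yampolsky and J. Yang. Structural instability of semi-Siegel H\'enon maps. arXiv:1908.06465.

\end{thebibliography}
\end{document}
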